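\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\Kb}{\overline{K_0}}
\newcommand{\eps}{\epsilon}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}

\begin{document}

\title[Varieties with maximal power-saving]
{Varieties with maximal power-saving in the Elekes--Szab\'o problem}
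\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $m\ge2$ and $\eps>0$ we construct an $m$-dimensional variety $V\subset\C^n$ which meets every grid of side $N$ in $O(N^{1+\eps})$ points. Equivalently, we give a fixed finite list of polynomials such that, on any finite set $P\subset\C^m$, one of them takes $\Omega(|P|^{1-\eps})$ distinct values. The construction works over every field which is not algebraic over a finite field. We deduce that every algebraic incidence problem can be simulated by an Elekes--Szab\'o problem with one-dimensional co-ordinates, and that Elekes--Szab\'o exponents are dense in $[1,\infty)$. The proof uses no incidence bounds. It is based on the product formula and on extremisers of a Brascamp--Lieb inequality.
\end{abstract}

\maketitle

\section{Introduction}

Let $V\subset\C^n$ be an algebraic set of positive dimension. By a \defn{grid of side $N$} we mean a product $A_1\times\dots\times A_n$ of subsets of $\C$ with at most $N$ elements each. Define the \defn{exponent} $e(V)$ to be the infimum of those $s$ for which
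\[ \Big|V\cap\prod_{i=1}^n A_i\Big| = O_{V,s}(N^s) \]
for all grids of side $N$. Any $N$ points of $V$ lie on such a grid, and no such grid contains more than $O_V(N^{\dim V})$ points of $V$. Hence
\[ 1\le e(V)\le \dim V. \]
The difference $\dim V-e(V)$ is the \defn{power-saving} of $V$.

The upper end of this range is understood. Elekes and Szab\'o \cite{ES} for surfaces in $\C^3$, and Bays and Breuillard \cite{BB} in general, proved that an irreducible $V$ has $e(V)=\dim V$ exactly when it is \emph{special}. This means that, up to a finite correspondence in each co-ordinate, $V$ is a product of connected subgroups of powers of one-dimensional algebraic groups.

Much less is known about how small the exponent can be. A non-special surface in $\C^3$ has $e(V)\le 11/6$ \cite{RSZ,Wa}, and for real surfaces and real grids the bound is $12/7$ \cite{SZ}. One might expect far fewer points as a rule, since a grid has only $nN$ parameters and each of its points on $V$ imposes a condition on them. But as far as we know, there is no variety of dimension at least $2$, in any number of co-ordinates, for which even $e(V)<3/2$ has been proved.

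We show that in every dimension the exponent comes arbitrarily close to the lower end of its range.

\begin{theorem}\label{thm:variety}
Let $m\ge2$ and $\eps>0$. There is a closed subvariety $V\subset\C^n$, for some $n$, which is defined over $\Q$ and isomorphic to $\C^m$, such that every grid of side $N$ satisfies
\[ \Big|V\cap\prod_{i=1}^n A_i\Big|\le 4(m+1)\,N^{1+\eps}. \]
\end{theorem}

This is really a statement about projections of finite sets, and the projections are explicit. In the rest of the paper $(K_0,t)$ denotes either $(\Q,2)$, or $(\F_\ell(t),t)$ with $\ell$ prime and $t$ transcendental, and $F$ is any field containing $K_0$. For $p=(x,y_1,\dots,y_{m-1})\in(F^\times)^m$ and $j\ge1$ put
\begin{equation}\label{eq:X}
X_j(p):=x\,y_1^{\,j}\,y_2^{\,j^2}\cdots y_{m-1}^{\,j^{m-1}}\,t^{\,j^m}.
\end{equation}

\begin{theorem}\label{thm:explicit}
For each $m\ge2$ there is a constant $C_m$ with the following property. Let $0<\eps\le1$ and $n\ge(2/\eps)^{C_m/\eps}$, and set
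\[ f_j:=X_j+y_1X_j^2+\dots+y_{m-1}X_j^m\qquad(1\le j\le n). \]
Then every finite set $P\subset(F^\times)^m$ satisfies
\[ |P|\le 4\,\prod_{j=1}^n|f_j(P)|^{(1+\eps)/n}. \]
\end{theorem}

In particular one of the $f_j$ takes at least $\frac14|P|^{1-\eps}$ values on $P$. The list $f_1,\dots,f_n$ does not depend on $P$, and $P$ need not be a product, be dense in a product, or be in general position.

\begin{example}
The familiar families of projections do not behave in this way. A finite list of linear forms parametrises a special variety, so it gives no power-saving. The projections from finitely many rational points of the plane give $e(V)\ge3/2$: there are $\Omega(B^3)$ points of $\mathbb{P}^2(\Q)$ of height at most $B$, and they lie on $O(B^2)$ lines through each centre. See \cite{ARS,RW} for more on such configurations.
\end{example}

\begin{example}[Sums and products along a graph]
Erd\H{o}s and Szemer\'edi \cite{ErSz} conjectured that if $P\subset A\times A$ is a graph on a set of integers with at least $|A|^{1+c}$ edges, then $x+y$ or $xy$ takes $|P|^{1-o(1)}$ values on $P$. This was disproved by Alon, Ruzsa and Solymosi \cite{ARS}. Theorem~\ref{thm:explicit} shows that the exponent $1-\eps$ does hold, for every graph on a set of non-zero complex numbers, once the two operations are replaced by the finitely many operations
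\[ 2^{j^2}xy^j+4^{j^2}x^2y^{2j+1},\qquad 1\le j\le n(\eps). \]
\end{example}

\begin{remark}
The hypothesis on the field is necessary. A field contains some $K_0$ if and only if it is not algebraic over a finite field. An infinite algebraic extension of a finite field has arbitrarily large finite subfields $\F_q$ containing the coefficients of any given list of polynomials. On $P=\F_q^m$ each of these polynomials takes at most $|P|^{1/m}$ values.
\end{remark}

The polynomial $X+y_1X^2+\dots+y_{m-1}X^m$ can be replaced by many others. To state the general result we need a definition. Write $y=(y_1,\dots,y_{m-1})$, and let $\Kb$ be an algebraic closure of $K_0$.

\begin{definition}\label{def:sep}
Let $g(X,y)=\sum_{i=a}^{b}g_i(y)X^i\in\Kb[X,y]$, where $1\le a<b$. Let $U$ be a Zariski-open subset of $(\Kb^\times)^{m-1}$ on which $g_a$ and $g_b$ do not vanish. We say that $g$ is \defn{$\Delta$-separating} on $U$ if for each $y\in U$ there are at most $\Delta$ pairs $(\rho,y')\in\Kb^\times\times U$ such that $g(\rho X,y')=g(X,y)$ identically in $X$.
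\end{definition}

Our main theorem is an inequality for the Shannon entropy $\Ent$.

\begin{theorem}\label{thm:main}
Let $m\ge2$, let $g$ be $\Delta$-separating on $U$, and let $F\supset\Kb$. Set $f_j(p):=g(X_j(p),y)$ for $p=(x,y)$. There is a constant $C$, depending only on $m$ and $g$, such that the following holds whenever $0<\eps\le1$ and $n\ge(2/\eps)^{C/\eps}$. Every random variable $\bp$ taking finitely many values in $F^\times\times U(F)$ satisfies
\[ \Ent(\bp)\le\frac{1+\eps}{n}\sum_{j=1}^n\Ent(f_j(\bp))+\log(4\Delta^2). \]
\end{theorem}

For surfaces this gives a dichotomy between the two ends of the range of exponents.

\begin{corollary}\label{cor:dichotomy}
Let $g\in\overline{\Q}[X,y]$ be a non-zero polynomial in two variables with $g(0,y)=0$. Let $V_n\subset\C^n$ be the Zariski closure of the image of
\[ (x,y)\longmapsto\big(g(2^{j^2}xy^j,y)\big)_{1\le j\le n}. \]
Then $V_n$ is a surface for all large $n$, and exactly one of the following holds:
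\begin{enumerate}[(i)]
\item $g(X,y)=G(X^kw(y))$ for some polynomials $G,w$ and some $k\ge1$, and $e(V_n)=2$ for all $n\ge2$;
\item $e(V_n)\le 1+O_g(\log\log n/\log n)$ as $n\to\infty$.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:variety} also allows a point of $\C^d$ to be replaced by finitely many scalars at almost no cost. For an algebraic set $V\subset(\C^d)^r$, define $e(V)$ as before, using arbitrary subsets $A_i\subset\C^d$ of size at most $N$. The Szemer\'edi--Trotter problem, the unit distance problem and the algebraic Zarankiewicz problems over $\C$ all ask for exponents of this kind.

\begin{corollary}\label{cor:universal}
For every algebraic set $V\subset(\C^d)^r$ and every $\eps>0$, there is an algebraic set $V'\subset\C^n$ isomorphic to $V$ with $e(V)\le e(V')\le(1+\eps)e(V)$. The exponents of irreducible subvarieties of the spaces $\C^n$ form a dense subset of $[1,\infty)$.
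\end{corollary}

\begin{remark}
Our varieties have large codimension. We do not improve the bound for an arbitrary non-special surface in $\C^3$, and we do not construct a surface in $\C^3$ with exponent close to $1$.
\end{remark}

\subsection{Method of proof}
After specialising, we may assume that $P$ lies in a global field. Fix a place $v$. Since $X$ divides $g$, the absolute value $|f_j|_v$ is to a first approximation a strictly increasing function of $|X_j|_v$. Suppose for a moment that this approximation were always valid. Then $f_j(p)=f_j(p')$ would force the ratio $\rho=X_j(p')/X_j(p)$ to have small height. The number $X_j(p)$, whose height is large, would be a root of the polynomial $g(X,y)-g(\rho X,y')$, whose coefficients have small height. So this polynomial would vanish identically, and $f_j$ would be essentially injective.

The approximation fails when $X_j$ is $v$-adically close to a non-zero root of $g(\cdot,y)$. By the product formula, the total amount of such closeness is comparable to the height of $X_j$, so it cannot be treated as a small error. We show instead that it occurs at different places from those which carry the absolute values of the $X_j$.

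To do so we put on $P$ a probability measure which is extremal for the inequality we want to prove. Consider the event that $p$ is far from the unit torus at $v$. This event is detected by almost all of the $f_j$. If it is rare, then conditioning on it would produce a better extremiser, and it follows that rare events of this kind account for a negligible part of the height. The places at which the event is not rare have controlled total weight. At such a place we use the factor $t^{j^m}$ in \eqref{eq:X}, which prevents many of the $X_j$ from being close to the same root, and we average over $j$.

\subsection{Related work}
The upper bounds quoted above come from incidence estimates of Szemer\'edi--Trotter type, as do the explicit savings of Chernikov, Peterzil and Starchenko \cite{CPS} for hypersurfaces of higher arity. Lewko \cite{Le} recently extended the Szemer\'edi--Trotter theorem to arbitrary fields. In the opposite direction, there is a non-special surface in $\C^3$ with $e(V)\ge3/2$ \cite{MRWZ}. Towers of number fields have now been used to disprove the sum-product conjecture over the reals \cite{BSSZ} and Elekes's conjecture on expanding polynomials \cite{Po}.

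The closest result to Theorem~\ref{thm:explicit} in spirit is the weak pinned distance theorem of \cite{OAI}: in any finite planar set $P$, almost every point is at $|P|^{1-\eps}$ distinct distances from the others. There the projections depend on $P$ and their number grows with $P$. Garaev and Konyagin \cite{GK} obtain a sharp expansion bound on Cartesian products by using some of the variables as digits and others to choose a base. Our $f_j$ are also positional expansions, in the base $X_j$. Theorem~\ref{thm:main} can be viewed as an algebraic counterpart, with a seed of bounded length, of the lossless condensers of \cite{GUV}.

We claim no priority for the general idea of using valuations and heights in counting problems. Splitting a set according to its $p$-adic valuations goes back to the work of Chang \cite{Ch} and Bourgain and Chang \cite{BC} on sums and products of integers. Diophantine geometry has been applied to the generalised sum-product problem of \cite{BB} by Harrison, Mudgal and Schmidt \cite{HMS}. The duality between entropy inequalities and Brascamp--Lieb inequalities, which we use in Section~\ref{sec:extremal}, is standard \cite{CC}.

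\subsection{Organisation of the paper}
Section~\ref{sec:setup} recalls heights and reduces the problem to global fields. Section~\ref{sec:extremal} constructs the extremal measure. Section~\ref{sec:local} contains the local estimates for $X_j$ and $f_j$. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and the other statements of this introduction are derived from it in Section~\ref{sec:consequences}.

\section{The arithmetic setup}\label{sec:setup}

The notation $A\ll B$ means $A\le CB$ for a constant $C$ depending only on $m$ and $g$. We write $\log^+u=\max(\log u,0)$ and $\log^-u=\max(-\log u,0)$.

\subsection{Places and heights}
We refer to \cite[Chapter~1]{BG} for this material. Equip $\Q$ with its usual absolute values. Equip $\F_\ell(t)$ with the absolute values $2^{\deg z}$ and $2^{-\deg(\varpi)\operatorname{ord}_\varpi z}$, where $\varpi$ runs over the monic irreducible polynomials.

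Let $K$ be a finite extension of $K_0$. For each place $v$ of $K$, let $|\cdot|_v$ be the corresponding extension of one of these absolute values. For a finitely supported function $\varphi$ on the set of places, write
\[ \int\varphi_v\,dv:=\sum_v\frac{[K_v:(K_0)_v]}{[K:K_0]}\,\varphi_v . \]
Let $\chi_v$ be $1$ if $v$ is archimedean and $0$ otherwise, so that $\int\chi_v\,dv\le1$.

The height of $z\in K$ is $h(z):=\int\log^+|z|_v\,dv$. In both of our settings $h(t)=\log2$. For $z\ne0$, the product formula $\int\log|z|_v\,dv=0$ gives
\begin{equation}\label{eq:product}
\int\log^-|z|_v\,dv=h(z),\qquad \int\big|\log|z|_v\big|\,dv=2h(z).
\end{equation}
We have $h(zz')\le h(z)+h(z')$ and $h(z\pm z')\le h(z)+h(z')+\log2$. If $\xi$ is a root of a non-zero polynomial $\sum_ic_iX^i$, then
\begin{equation}\label{eq:root}
h(\xi)\le\sum_ih(c_i)+\log2 .
\end{equation}

\subsection{Depths}
Let $\Omega$ be the set of pairs $(v,s)$, where $v$ is a place and $s>0$ is a real number, equipped with the measure $dv\,ds$. We denote the measure of $\Omega'\subset\Omega$ by $|\Omega'|$. If $\varphi_v\ge0$ is a random variable for each $v$, then
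\begin{equation}\label{eq:layer}
\E\int\varphi_v\,dv=\int_\Omega\Pr(\varphi_v>s).
\end{equation}

\subsection{Specialisation}

\begin{lemma}\label{lem:special}
It suffices to prove Theorem~\ref{thm:main} for $F=\Kb$.
\end{lemma}

\begin{proof}
Let $P$ be the finite set of values of $\bp$. Consider the $\Kb$-subalgebra of $F$ generated by the co-ordinates of the points of $P$ and by the inverses of the following elements:
\begin{itemize}
\item each of these co-ordinates;
\item one non-zero co-ordinate of $p-p'$, for each pair of distinct points $p,p'\in P$;
\item for each $(x,y)\in P$, a non-zero value at $y$ of some polynomial over $\Kb$ vanishing on the complement of $U$.
\end{itemize}
This algebra is finitely generated, so by the Nullstellensatz it has a $\Kb$-homomorphism $\phi$ to $\Kb$. The induced map sends $P$ injectively into $\Kb^\times\times U$. Hence $\Ent(\phi(\bp))=\Ent(\bp)$. Also $f_j(\phi(\bp))=\phi(f_j(\bp))$, which has entropy at most $\Ent(f_j(\bp))$.
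\end{proof}

\section{Extremal measures}\label{sec:extremal}

This section involves no algebra. Let $P$ be a non-empty finite set, and let $\pi_j:P\to B_j$, for $1\le j\le n$, be maps to finite sets. Let $0<\eps\le1$ and $\theta:=(1+\eps)/n$. Define
\[ \Lambda:=\max\ \sum_{p\in P}\prod_{j=1}^n\alpha_j(\pi_jp)^\theta , \]
where the maximum is over probability measures $\alpha_j$ on $B_j$. It is attained by compactness, and it is positive.

\begin{lemma}\label{lem:dual}
Every random variable $\bp$ with values in $P$ satisfies
\[ \Ent(\bp)\le\theta\sum_j\Ent(\pi_j\bp)+\log\Lambda . \]
\end{lemma}

\begin{proof}
Let $\nu$ be the law of $\bp$ and $\nu_j$ that of $\pi_j\bp$. By Jensen's inequality,
\[ \Ent(\bp)-\theta\sum_j\Ent(\pi_j\bp)=\E\log\frac{\prod_j\nu_j(\pi_j\bp)^\theta}{\nu(\bp)}\le\log\sum_{p\in P}\prod_j\nu_j(\pi_jp)^\theta\le\log\Lambda.\qedhere \]
\end{proof}

Now fix $\alpha_1,\dots,\alpha_n$ attaining the maximum. The \defn{extremal measure} is the probability measure
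\[ \mu(p):=\Lambda^{-1}\prod_{j=1}^n\alpha_j(\pi_jp)^\theta . \]
If $\varphi_j$ are positive functions on the $B_j$, then comparing the $\alpha_j$ with the probability measures proportional to $\varphi_j\alpha_j$ gives
\begin{equation}\label{eq:BL}
\E_\mu\prod_j\varphi_j(\pi_jp)^\theta\le\prod_j\big(\E_{\alpha_j}\varphi_j\big)^\theta .
\end{equation}
Take $\varphi_j=1+u\varphi$ for one index $j$, where $\varphi$ is any real function on $B_j$, and take the other functions equal to $1$. Then \eqref{eq:BL} holds for all small $u$ of either sign, with equality at $u=0$. Differentiating there gives $\E_\mu\varphi(\pi_jp)=\E_{\alpha_j}\varphi$. So \emph{$\alpha_j$ is the image of $\mu$ under $\pi_j$}.

The next lemma says that a rare event cannot be accurately detected by almost all of the $\pi_j$.

\begin{lemma}\label{lem:rare}
Let $E_j\subset B_j$ and $\bar\alpha:=\frac1n\sum_j\alpha_j(E_j)$. Suppose that $E\subset P$ is such that each $p\in E$ has $\pi_jp\in E_j$ for at least $(1-\eps/4)n$ indices $j$. If $\mu(E)\le\sigma\le1$, then
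\[ \mu(E)\le4\,\sigma^{\eps/3}\,\bar\alpha . \]
\end{lemma}

\begin{proof}
If $\bar\alpha=0$ then $\mu(E)=0$. Otherwise, apply \eqref{eq:BL} with $\varphi_j=1+\bar\alpha^{-1}1_{E_j}$. By the inequality of arithmetic and geometric means, the right-hand side is at most $2^{1+\eps}\le4$. Since $(1+\eps)(1-\eps/4)\ge1+\eps/2$, the product on the left is at least $\bar\alpha^{-1-\eps/2}$ on $E$. Thus $\mu(E)\le4\bar\alpha^{1+\eps/2}$, and so
\[ \mu(E)=\mu(E)^{\frac{\eps}{2+\eps}}\,\mu(E)^{\frac1{1+\eps/2}}\le\sigma^{\eps/3}\cdot4\bar\alpha.\qedhere \]
\end{proof}

On the other hand, if $\Lambda$ is large then every point lies in many non-trivial fibres.

\begin{lemma}\label{lem:fibres}
Suppose $\Lambda>4$ and $\mu(p)>0$. Then $\mu(p)\le\frac12\alpha_j(\pi_jp)$ for at least $\eps n/2$ indices $j$.
\end{lemma}

\begin{proof}
The ratios $r_j:=\mu(p)/\alpha_j(\pi_jp)$ lie in $[\mu(p),1]$, and by the definition of $\mu$ we have $\prod_jr_j^\theta=\mu(p)^\eps/\Lambda$. If fewer than $\eps n/2$ of them were at most $1/2$, we would have
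\[ \prod_jr_j^\theta\ge2^{-1-\eps}\mu(p)^{\eps(1+\eps)/2}\ge\tfrac14\,\mu(p)^\eps , \]
contradicting $\Lambda>4$.
\end{proof}

\section{Local estimates}\label{sec:local}

Fix $g$ and $U$ as in Definition~\ref{def:sep}, and put $d:=b-a\ge1$. Let $P\subset\Kb^\times\times U$ be finite. For $p=(x,y)\in P$ factorise
\begin{equation}\label{eq:factor}
g(X,y)=g_a(y)\,X^a\prod_{i=1}^d\Big(1-\frac X{\xi_i}\Big),\qquad \xi_i=\xi_i(y)\in\Kb^\times .
\end{equation}
The roots $\xi_i$ do not depend on $j$. Let $K$ be a finite extension of $K_0$ containing the coefficients of $g$, the co-ordinates of the points of $P$, and all these roots. Indices $j$ range over $\{1,\dots,n\}$. We assume throughout this section that $\eps n/8\ge(m+1)d$.

\subsection{The size of the monomials}
Define
\begin{align*}
\lambda_{j,v}(p)&:=\log|X_j(p)|_v,\\
W_v(p)&:=\big|\log|x|_v\big|+\sum_{r=1}^{m-1}n^r\big|\log|y_r|_v\big|+n^m\big|\log|t|_v\big|,\\
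w(p)&:=\int W_v(p)\,dv=2\Big(h(x)+\sum_{r=1}^{m-1}n^rh(y_r)+n^m\log2\Big).
\end{align*}
Then $|\lambda_{j,v}|\le W_v$, and
\begin{equation}\label{eq:small}
w(p)\ge n^m,\qquad 1+\sum_rh(y_r)\le\frac{w(p)}n,\qquad h(f_j(p))\ll w(p).
\end{equation}
The upper bound for $|\lambda_{j,v}|$ is nearly attained for most $j$.

\begin{lemma}\label{lem:remez}
There is $c\in(0,1)$, depending only on $m$, such that the following hold for every $p\in P$, with $\kappa:=c\,\eps^m$.
\begin{enumerate}[(i)]
\item For each place $v$, fewer than $\eps n/8$ indices $j$ have $|\lambda_{j,v}(p)|<\kappa W_v(p)$.
\item Fewer than $\eps n/8$ indices $j$ have $2h(X_j(p))<\kappa w(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any set $J$ of at least $\eps n/8$ indices contains elements $j_0<\dots<j_m$ whose consecutive differences are at least $\eps n/(16(m+1))$. By \eqref{eq:X}, $\lambda_{j,v}(p)$ is a polynomial of degree at most $m$ in $j/n$, and the absolute values of its coefficients sum to $W_v(p)$. Lagrange interpolation at the points $j_l/n\in[0,1]$ therefore gives, for every $v$,
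\[ W_v(p)\le O_m(\eps^{-m})\sum_{l=0}^m|\lambda_{j_l,v}(p)| . \]
If $c$ is small enough, this shows that $J$ cannot consist of indices as in (i). Integrating over $v$ and using \eqref{eq:product} gives (ii) in the same way.
\end{proof}

\subsection{Proximity to the roots}
If $f_j(p)\ne0$, define
\[ S_{j,v}(p):=\big|\log|f_j(p)|_v\big|,\qquad Z_{j,v}(p):=\sum_{i=1}^d\log^-\Big|1-\frac{X_j(p)}{\xi_i}\Big|_v . \]
If $f_j(p)=0$, set both quantities equal to $0$. Define also
\[ R_v(p):=\big|\log|g_a(y)|_v\big|+\sum_{i=1}^d\big|\log|\xi_i|_v\big|+d\,\chi_v\log2 . \]
This will be our error term. By \eqref{eq:product}, \eqref{eq:root} and \eqref{eq:small},
\begin{equation}\label{eq:R}
\int R_v(p)\,dv\ll\frac{w(p)}n .
\end{equation}
Let $\psi(\lambda):=a\lambda+d\max(\lambda,0)$. As $a\ge1$, we have $|\psi(\lambda)-\psi(\lambda')|\ge|\lambda-\lambda'|$ for all real $\lambda,\lambda'$.

\begin{lemma}\label{lem:tropical}
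If $f_j(p)\neq0$, then at every place $v$:
\begin{enumerate}[(i)]
\item $\big|\log|f_j(p)|_v-\psi(\lambda_{j,v}(p))+Z_{j,v}(p)\big|\le R_v(p)$;
\item $|\lambda_{j,v}(p)|\le S_{j,v}(p)+R_v(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop $p$, $j$ and $v$ from the notation. By \eqref{eq:factor},
\[ \log|f|=\log|g_a(y)|+a\lambda+\sum_i\log^+|1-X/\xi_i|-Z . \]
Each term $\log^+|1-X/\xi_i|$ is within $\chi\log2$ of $\log^+|X/\xi_i|$, which is within $\big|\log|\xi_i|\big|$ of $\max(\lambda,0)$. This proves (i).

If $\lambda\le0$, then (i) gives $\log|f|\le\lambda+R$. If $\lambda>0$ and $Z=0$, it gives $\log|f|\ge\lambda-R$. In both cases (ii) follows. If $\lambda>0$ and $Z>0$, then $|X/\xi_i|\le2^\chi$ for some $i$, so $\lambda\le R$ and (ii) holds again.
\end{proof}

We now show that few of the $X_j$ can be close to the roots at the same time. Given distinct indices $j_0,\dots,j_m$, put
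\[ Q:=\prod_{l<l'}|j_l-j_{l'}|,\qquad c_l:=\frac{Q}{\prod_{l'\ne l}(j_l-j_{l'})} . \]
The $c_l$ are integers with $|c_l|\le Q$. By the formula for an $m$-th divided difference, $\sum_lc_lj_l^r$ equals $0$ for $0\le r<m$ and equals $Q$ for $r=m$. Hence for every $\xi\ne0$,
\begin{equation}\label{eq:divided}
\prod_{l=0}^m\Big(\frac{X_{j_l}(p)}{\xi}\Big)^{c_l}=t^Q .
\end{equation}
Since $t$ is not a root of unity, each $\xi_i$ equals $X_j(p)$ for at most $m$ indices $j$. Therefore
\begin{equation}\label{eq:zeros}
\#\{j:f_j(p)=0\}\le md\le\eps n/8\qquad\text{for each }p\in P.
\end{equation}
The same identity has the following quantitative consequence.

\begin{lemma}\label{lem:roots}
Let $0<\gamma\le1$, and suppose $n\ge L:=\lceil2md/\gamma\rceil$. There is a set $\Omega^*\subset\Omega$ with $|\Omega^*|\ll\gamma^{-m(m+1)}$ such that, for every $(v,s)\notin\Omega^*$ and every $p\in P$, at most $\gamma n$ indices $j$ have $Z_{j,v}(p)>s$.
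\end{lemma}

\begin{proof}
Let $Q_0:=L^{m(m+1)/2}$, and let $\Omega^*$ be the set of $(v,s)$ with
\[ s\le d\sum_{Q=1}^{Q_0}\log^-|t^Q-1|_v+d\,\chi_v\log\big(4(m+1)Q_0\big). \]
Since $h(t^Q-1)\le(Q+1)\log2$, we have $|\Omega^*|\ll Q_0^2\ll\gamma^{-m(m+1)}$.

Suppose that more than $\gamma n$ indices have $Z_{j,v}(p)>s$, and put $u:=\exp(-s/d)<1$. Then there is a root $\xi=\xi_i$ such that $|X_j(p)/\xi-1|_v<u$ for more than $\gamma n/d$ indices. We can cover $\{1,\dots,n\}$ by at most $2n/L\le\gamma n/(md)$ intervals of $L$ consecutive integers. So one of these intervals contains $m+1$ such indices $j_0,\dots,j_m$. For these, \eqref{eq:divided} holds with $1\le Q\le Q_0$.

If $v$ is non-archimedean, the elements $z$ with $|z-1|_v<u$ form a multiplicative group. Hence $|t^Q-1|_v<u$, and $(v,s)\in\Omega^*$.

If $v$ is archimedean, then $t=2$. If we had $u\le1/(4(m+1)Q_0)$, taking logarithms of absolute values in \eqref{eq:divided} would give $Q\log2\le2(m+1)Q_0u\le1/2$, which is false. So $u>1/(4(m+1)Q_0)$, and again $(v,s)\in\Omega^*$.
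\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

By Lemma~\ref{lem:special} we may assume that $\bp$ takes its values in a finite set $P\subset\Kb^\times\times U$. We keep the notation of Section~\ref{sec:local}.

\subsection{Parameters}
Let $\kappa$ be as in Lemma~\ref{lem:remez}. Let $c_0\in(0,1)$ be a small constant, to be chosen at the end in terms of $m$ and $g$ only. Put
\[ \delta:=c_0\eps\kappa,\qquad\sigma:=(\delta\kappa)^{3/\eps},\qquad\gamma:=\delta\sigma . \]
We assume that $n\ge8(m+1)d\,\gamma^{-m-2}$. This holds for $n\ge(2/\eps)^{C/\eps}$ with a suitable $C$. It implies the lower bounds on $n$ required in Section~\ref{sec:local}, and it gives
\begin{equation}\label{eq:params}
\frac{\sigma^{\eps/3}}\kappa=\frac\gamma\sigma=\delta,\qquad\frac1n\le\frac1{\kappa n}\le\delta,\qquad\frac{\gamma^{-m(m+1)}}{n^m}\le\delta .
\end{equation}
None of the implied constants below depends on $c_0$.

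\subsection{Removing the trivial coincidences}
For points $p=(x,y)$ and $p'=(x',y')$ of $P$, write $p\sim_jp'$ if $g(X_j(p)T,y)=g(X_j(p')T,y')$ as polynomials in $T$. This is an equivalence relation. It says that $g(\rho X,y')=g(X,y)$ identically, where $\rho=X_j(p')/X_j(p)$. Given $p$, the pair $(\rho,y')$ determines $p'$. So each class has at most $\Delta$ elements.

Give the elements of each class distinct labels from $\{1,\dots,\Delta\}$, and let $\pi_j(p)$ be the pair consisting of $f_j(p)$ and the label of $p$. Then $\Ent(\pi_j\bp)\le\Ent(f_j(\bp))+\log\Delta$. By Lemma~\ref{lem:dual}, the theorem will follow if we show that $\Lambda\le4$ for the maps $\pi_j$.

Suppose that $\pi_jp=\pi_jp'$ and $p\ne p'$. Then $p\not\sim_jp'$, so $X_j(p)$ is a root of the non-zero polynomial $\sum_i\big(g_i(y)-\rho^ig_i(y')\big)X^i$. By \eqref{eq:root} and \eqref{eq:small},
\begin{equation}\label{eq:liouville}
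h(X_j(p))\ll h\Big(\frac{X_j(p')}{X_j(p)}\Big)+\frac{w(p)+w(p')}n .
\end{equation}

\subsection{Separating the monomials from the roots}
Let $\mu$ be the extremal measure for the maps $\pi_j$. Put
\[ \W:=\E_\mu w(p),\qquad q(v,s):=\mu(W_v>s),\qquad z_j(v,s):=\mu(Z_{j,v}>s). \]
Then $\int_\Omega q=\W$ by \eqref{eq:layer}, and $\W\ge n^m$ by \eqref{eq:small}. The key estimate is that, for most $j$, the functions $q$ and $z_j$ have almost disjoint supports.

\begin{proposition}\label{prop:separation}
We have $\displaystyle\frac1n\sum_{j=1}^n\int_\Omega\min(q,z_j)\ll\delta\W$.
\end{proposition}

\begin{proof}
We treat separately the regions $q\le\sigma$ and $q>\sigma$.

\emph{The region $q\le\sigma$.} Fix $(v,s)$ in this region, and let
\[ E:=\{p:W_v(p)>s,\ R_v(p)\le\kappa s/2\}. \]
Then $\mu(E)\le\sigma$. Let $p\in E$. By Lemma~\ref{lem:remez}(i) and \eqref{eq:zeros}, all but at most $\eps n/4$ indices $j$ satisfy both $|\lambda_{j,v}(p)|>\kappa s$ and $f_j(p)\ne0$. For these indices, Lemma~\ref{lem:tropical}(ii) gives $S_{j,v}(p)>\kappa s/2$. This last condition depends only on $\pi_jp$. So Lemma~\ref{lem:rare} applies, and
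\[ q(v,s)\le\frac{4\sigma^{\eps/3}}n\sum_j\mu(S_{j,v}>\kappa s/2)+\mu(R_v>\kappa s/2). \]
We integrate this using \eqref{eq:layer}. We have $\int S_{j,v}\,dv=2h(f_j(p))\ll w(p)$, and the integral of $R_v$ is bounded in \eqref{eq:R}. Hence, by \eqref{eq:params},
\[ \int_{\{q\le\sigma\}}q\ll\Big(\frac{\sigma^{\eps/3}}\kappa+\frac1{\kappa n}\Big)\W\ll\delta\W . \]

\emph{The region $q>\sigma$.} This region has measure at most $\W/\sigma$, by Markov's inequality. Let $\Omega^*$ be given by Lemma~\ref{lem:roots}. Outside $\Omega^*$ we have $\frac1n\sum_jz_j\le\gamma$, and on $\Omega^*$ we have $z_j\le1$. So by \eqref{eq:params} and the bound $\W\ge n^m$,
\[ \frac1n\sum_j\int_{\{q>\sigma\}}z_j\le\frac\gamma\sigma\W+|\Omega^*|\ll\delta\W.\qedhere \]
\end{proof}

\subsection{Two points in the same fibre}
For each $j$, let $\E_j$ denote expectation with respect to the following random pair $(p,p')$. First choose $p$ according to $\mu$, and then choose $p'$ according to $\mu$ conditioned on $\pi_jp'=\pi_jp$. Each of $p$ and $p'$ has law $\mu$.

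\begin{proposition}\label{prop:ratio}
We have $\displaystyle\frac1n\sum_{j=1}^n\E_j\Big[1_{f_j(p)\ne0}\;h\Big(\frac{X_j(p')}{X_j(p)}\Big)\Big]\ll\delta\W$.
\end{proposition}

\begin{proof}
Fix $j$ and $v$, and use a prime to denote quantities evaluated at $p'$. Suppose that $f_j(p)=f_j(p')\ne0$. By Lemma~\ref{lem:tropical}(i),
\[ |\lambda-\lambda'|\le|\psi(\lambda)-\psi(\lambda')|\le Z+Z'+R+R'. \]
We also have $|\lambda-\lambda'|\le W+W'$. Combining the two bounds gives
\begin{multline*}
|\lambda-\lambda'|\le\min(W,Z)+\min(W,Z')\\+\min(W',Z)+\min(W',Z')+R+R'.
\end{multline*}
Whatever the joint law of $p$ and $p'$, each of the four minima exceeds $s$ with probability at most $\min(q(v,s),z_j(v,s))$. Now integrate over $v$ and take expectations. By \eqref{eq:product}, \eqref{eq:layer} and \eqref{eq:R}, we obtain
\[ 2\,\E_j\Big[1_{f_j(p)\ne0}\;h\Big(\frac{X_j(p')}{X_j(p)}\Big)\Big]\le4\int_\Omega\min(q,z_j)+O(\W/n). \]
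Average over $j$ and apply Proposition~\ref{prop:separation}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose for a contradiction that $\Lambda>4$, and consider
\[ I:=\frac1n\sum_{j=1}^n\E_j\big[1_{p\ne p'}\,1_{f_j(p)\ne0}\;h(X_j(p))\big]. \]
By \eqref{eq:liouville} and Proposition~\ref{prop:ratio}, we have $I\ll\delta\W=c_0\eps\kappa\W$.

For a lower bound, fix $p$ with $\mu(p)>0$. By Lemma~\ref{lem:fibres}, there are at least $\eps n/2$ indices $j$ for which the probability that $p'\ne p$, given $p$, is at least $1/2$. By Lemma~\ref{lem:remez}(ii) and \eqref{eq:zeros}, at least $\eps n/4$ of these indices also satisfy $h(X_j(p))\ge\kappa w(p)/2$ and $f_j(p)\ne0$. Averaging over $p$ gives
\[ I\ge\frac\eps4\cdot\frac12\cdot\frac\kappa2\,\W=\frac{\eps\kappa\W}{16}. \]
Since $0<\W<\infty$, the two bounds are incompatible if $c_0$ is small enough in terms of $m$ and $g$. Hence $\Lambda\le4$.
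\end{proof}

\section{Consequences for grids}\label{sec:consequences}

Taking $\bp$ uniform on a finite set $P\subset F^\times\times U(F)$ in Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:count}
|P|\le4\Delta^2\prod_{j=1}^n|f_j(P)|^{(1+\eps)/n}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
We may replace $F$ by its algebraic closure. The polynomial $g=X+y_1X^2+\dots+y_{m-1}X^m$ is $1$-separating on the whole torus $(\Kb^\times)^{m-1}$. Indeed, if $g(\rho X,y')=g(X,y)$, then the coefficient of $X$ gives $\rho=1$, and the other coefficients give $y'=y$. Now apply \eqref{eq:count}. The constants in the proof depend on $g$ only through its degree and the heights of its coefficients, so here they depend only on $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:variety}]
We may assume $\eps\le1$. Take $f_1,\dots,f_{n}$ as in Theorem~\ref{thm:explicit}, with $t=2$. These are polynomials with integer coefficients. Write $\mathbf 1=(1,\dots,1)$, and let $\Phi$ be the map on $\C^m$ whose co-ordinates are $z_1,\dots,z_m$ together with the polynomials
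\[ f_j(z+\tau\mathbf 1),\qquad1\le j\le n,\quad\tau\in\{0,1,\dots,m\}. \]
This is a closed embedding. Let $V$ be its image.

Let $P\subset\C^m$ be the preimage under $\Phi$ of a grid of side $N$. For each $z\in P$ there is some $\tau$ with $z+\tau\mathbf 1\in(\C^\times)^m$, since each co-ordinate of $z$ rules out at most one value of $\tau$. For a fixed $\tau$, every $f_j$ takes at most $N$ values on $(P+\tau\mathbf 1)\cap(\C^\times)^m$. By Theorem~\ref{thm:explicit}, this set has at most $4N^{1+\eps}$ elements. Summing over $\tau$ gives the result.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
Suppose first that $g=G(X^kw(y))$. Then $G$ is non-constant and $w\ne0$. Putting $u=x^kw(y)$, we see that $V_n$ is the closure of the image of
\[ (u,y)\longmapsto\big(G(2^{kj^2}u\,y^{kj})\big)_{1\le j\le n}. \]
For $n\ge2$ this map has fibres of bounded size on $(\C^\times)^2$, so $V_n$ is a surface. Let $u$ and $y$ range over $\{2,4,\dots,2^M\}$. We obtain $\Omega(M^2)$ points of $V_n$ on a grid of side $O(M)$, so $e(V_n)=2$.

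Now suppose that $g$ is not of this form. Write $g=\sum_{i\in J}g_i(y)X^i$ with all $g_i\ne0$. We claim that one of the rational functions $g_i^{i'}/g_{i'}^{\,i}$, for $i,i'\in J$, is non-constant. If not, then at each point of the affine line the quantity $\operatorname{ord}(g_i)/i$ is independent of $i\in J$. Its product with $k:=\gcd J$ is then an integer. So each $g_i$ is a constant multiple of $w^{i/k}$ for a single polynomial $w$, and $g$ has the excluded form. This proves the claim.

Let $U$ be the set of $y\ne0$ at which no $g_i$ vanishes. If $y,y'\in U$ and $g(\rho X,y')=g(X,y)$, then $\rho^ig_i(y')=g_i(y)$ for all $i\in J$. Hence each $g_i^{i'}/g_{i'}^{\,i}$ takes the same value at $y$ and at $y'$. Given $y$, this leaves boundedly many choices for $y'$, and then boundedly many for $\rho$. So $g$ is $\Delta$-separating on $U$ for some $\Delta$.

For large $n$ we may apply \eqref{eq:count} with $\eps=O_g(\log\log n/\log n)$. It shows that at most $4\Delta^2N^{1+\eps}$ points of $\C^\times\times U(\C)$ are mapped into any grid of side $N$. In particular the map has finite fibres on this set, so $V_n$ is a surface. The image of this set is constructible and dense in $V_n$. The rest of $V_n$ therefore has dimension at most $1$, and contains $O_{g,n}(N)$ points of the grid. Thus $e(V_n)\le1+\eps$.
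\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:universal}]
For the first statement we may assume $d\ge2$. Let $\Phi$ be the embedding of $\C^d$ constructed in the proof of Theorem~\ref{thm:variety}, and let $V'$ be the image of $V$ under $\Phi\times\dots\times\Phi$. A set of $N$ points of $\C^d$ is mapped by $\Phi$ into a grid of side $N$, so $e(V')\ge e(V)$. Conversely, the preimage of a grid of side $N$ has $O_d(N^{1+\eps})$ elements, so $e(V')\le(1+\eps)e(V)$.

For the second statement, let $1\le d\le r$ be integers. Let $V$ be the image of the linear map which sends a point of $\C^r$ to the list of its projections to all $\binom rd$ sets of $d$ co-ordinates. By Shearer's inequality \cite{CGFS}, a subset of $\C^r$ all of whose projections have at most $N$ elements has at most $N^{r/d}$ elements. Product sets show that this exponent is attained. So $e(V)=r/d$, and the first statement provides irreducible varieties with one-dimensional co-ordinates whose exponents are arbitrarily close to $r/d$.
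\end{proof}

The number of projections in Theorem~\ref{thm:explicit} must grow as $\eps\to0$. Indeed, taking $P$ to be a large subset of a level set of $f_1$ shows that $n\ge(1+\eps)/\eps$. This argument relies on the averaging over $j$, and it places no restriction on the arity in Theorem~\ref{thm:variety}. We end with two questions.

\begin{question}
Are there surfaces in $\C^3$ with exponent arbitrarily close to $1$?
\end{question}

\begin{question}
Is there a variety of dimension at least $2$ with exponent exactly $1$?
\end{question}

\begin{thebibliography}{99}

\bibitem{ARS} N.~Alon, I.~Ruzsa and J.~Solymosi, \emph{Sums, products, and ratios along the edges of a graph}, Publ. Mat. \textbf{64} (2020), 143--155.

\bibitem{BB} M.~Bays and E.~Breuillard, \emph{Projective geometries arising from Elekes--Szab\'o problems}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{54} (2021), 627--681.

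\bibitem{BSSZ} T.~F.~Bloom, W.~Sawin, C.~Schildkraut and D.~Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.

\bibitem{BG} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{BC} J.~Bourgain and M.-C.~Chang, \emph{On the size of $k$-fold sum and product sets of integers}, J. Amer. Math. Soc. \textbf{17} (2004), 473--497.

\bibitem{CC} E.~Carlen and D.~Cordero-Erausquin, \emph{Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities}, Geom. Funct. Anal. \textbf{19} (2009), 373--405.

\bibitem{Ch} M.-C.~Chang, \emph{The Erd\H{o}s--Szemer\'edi problem on sum set and product set}, Ann. of Math. (2) \textbf{157} (2003), 939--957.

\bibitem{CPS} A.~Chernikov, Y.~Peterzil and S.~Starchenko, \emph{Model-theoretic Elekes--Szab\'o for stable and o-minimal hypergraphs}, Duke Math. J. \textbf{173} (2024).

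\bibitem{CGFS} F.~Chung, R.~Graham, P.~Frankl and J.~Shearer, \emph{Some intersection theorems for ordered sets and graphs}, J. Combin. Theory Ser. A \textbf{43} (1986), 23--37.

\bibitem{ES} G.~Elekes and E.~Szab\'o, \emph{How to find groups? (and how to use them in Erd\H{o}s geometry?)}, Combinatorica \textbf{32} (2012), 537--571.

\bibitem{ErSz} P.~Erd\H{o}s and E.~Szemer\'edi, \emph{On sums and products of integers}, Studies in pure mathematics, Birkh\"auser, 1983, 213--218.

\bibitem{GK} M.~Z.~Garaev and S.~V.~Konyagin, \emph{On polynomial expanders with many variables and applications}, arXiv:2608.26349.

\bibitem{GUV} V.~Guruswami, C.~Umans and S.~Vadhan, \emph{Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes}, J. ACM \textbf{56} (2009), Art.~20.

\bibitem{HMS} J.~Harrison, A.~Mudgal and H.~Schmidt, \emph{Uniform sum-product phenomenon for algebraic groups and Bremner's conjecture}, arXiv:2603.06483.

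\bibitem{Le} M.~Lewko, \emph{A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem{MRWZ} M.~Makhul, O.~Roche-Newton, A.~Warren and F.~de~Zeeuw, \emph{Constructions for the Elekes--Szab\'o and Elekes--R\'onyai problems}, Electron. J. Combin. \textbf{27} (2020).

\bibitem{OAI} OpenAI, \emph{The weak pinned planar distance theorem}, preprint, September 2026, github.com/openai/math.

\bibitem{Po} C.~Pohoata, \emph{Split primes and the Elekes--R\'onyai problem}, arXiv:2606.13619.

\bibitem{RSZ} O.~E.~Raz, M.~Sharir and F.~de~Zeeuw, \emph{Polynomials vanishing on Cartesian products: the Elekes--Szab\'o theorem revisited}, Duke Math. J. \textbf{165} (2016), 3517--3566.

\bibitem{RW} O.~Roche-Newton and A.~Warren, \emph{Improved bounds for pencils of lines}, Proc. Amer. Math. Soc. \textbf{149} (2021).

\bibitem{SZ} J.~Solymosi and J.~Zahl, \emph{Improved Elekes--Szab\'o type estimates using proximity}, J. Combin. Theory Ser. A \textbf{201} (2024).

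\bibitem{Wa} H.~Wang, \emph{Exposition of Elekes Szabo paper}, arXiv:1512.04998.

\end{thebibliography}

\end{document}
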